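# Generic non-trapping metrics are lens rigid in dimension three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a compact manifold with boundary of dimension at least three, we show that a Baire generic smooth metric which is non-trapping and has strictly convex boundary is determined by its lens data among all compact Riemannian manifolds. Conjugate points are allowed, no convex foliation is assumed, and the competitor need not be close to the given metric. In particular, Michel's conjecture holds for a residual set of simple metrics. We also prove a version for incomplete data which allows non-convex boundary and trapping.

## 1. Introduction

Let $M$ be a compact connected manifold of dimension $n\ge3$ with nonempty boundary. All manifolds and metrics are smooth, and $\mathcal M(M)$ denotes the space of metrics with the $C^\infty$ topology.

The *tangential momentum* of a unit vector $v$ based on a hypersurface $H$ is $g(v,\cdot)|_{TH}\in T^*H$. For $z$ in the open unit ball bundle $B^*\partial M$, let $\gamma_z$ be the unit speed geodesic entering $M$ with tangential momentum $z$. If it returns to $\partial M$, let $\ell(z)$ be the first return time and $\sigma(z)$ the tangential momentum at that time. The pair $(\sigma,\ell)$ is the *lens data*. We call $\gamma_z|_{[0,\ell(z)]}$ a *chord* if it returns transversally, that is, if $|\sigma(z)|<1$. Such $z$ form an open set $\mathcal C_g$, on which $\sigma$ and $\ell$ are smooth.

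A *competitor* of $(M,g)$ is any compact connected $(\hat M,\hat g)$ with $\partial\hat M=\partial M$ and the same induced boundary metric. Its objects carry a hat. The lens rigidity conjecture says that a non-trapping manifold is isometric to every competitor with the same lens data (see [SU09]). For simple manifolds this is Michel's boundary rigidity conjecture [Mi], proved for surfaces in [PU].

### Previous results for $n\ge3$

* **Generic local results.** Stefanov and Uhlmann [SU09] consider data on an open set $\mathcal D$ which is *complete*: every covector is conormal to a geodesic from $\mathcal D$ without conjugate points. Under a further topological condition, they prove uniqueness for two metrics that are both close to a metric in an open dense set. For simple metrics, [SU05] gives generic local uniqueness, and uniqueness for an open dense set of *pairs*. Neither statement excludes a distant competitor of a given metric.
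* **Other local results.** Certain fold caustics are treated in [BZ], and hyperbolic trapped sets without conjugate points in [Gu, CGL].
* **Global results.** Burago and Ivanov [BI1, BI2] treat almost flat and almost hyperbolic metrics, and Vargo [Va] treats pairs of analytic metrics. Stefanov, Uhlmann and Vasy [SUV] prove lens rigidity under a strictly convex foliation condition. That condition can fail even for simple metrics [Am, La].

To our knowledge, it was not known that a dense set of simple metrics is boundary rigid. See [Yi, §1.2] for a recent account.

### New results

There is a residual set $\mathcal R\subset\mathcal M(M)$, depending only on $M$, for which the following four statements hold.

**Theorem 1.** *Let $g\in\mathcal R$ be non-trapping with strictly convex boundary. Every competitor with the same lens data is isometric to $(M,g)$ by a map fixing the boundary.*

The non-trapping metrics with strictly convex boundary form an open set, and so do the simple metrics. Hence $\mathcal R$ is residual in both classes.

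**Corollary 2.** *Let $g\in\mathcal R$ be simple. Every simple manifold with the same boundary distance function is isometric to $(M,g)$ by a map fixing the boundary.*

Both follow from a theorem on incomplete data which assumes neither convexity nor non-trapping.

**Theorem 3.** *Let $g\in\mathcal R$, let $\mathcal D\subset\mathcal C_g$ be open, and let $(\hat M,\hat g)$ be a competitor with $\hat\sigma=\sigma$ on $\mathcal D$. Suppose that each connected component of $\mathcal D$ contains at least one $z$ for which $\hat\gamma_z$ has no conjugate points. Then $\hat\ell=\ell$ on $\mathcal D$, and*
$$\Psi(\hat\gamma_z(t))=\gamma_z(t)$$
*defines a local isometry from the open set $\hat\Omega=\bigcup_{z\in\mathcal D}\hat\gamma_z\subset\hat M$ to $M$, equal to the identity on $\hat\Omega\cap\partial M$. If $\hat\Omega=\hat M$, then $\Psi$ is an isometry onto $M$.*

Say that a relatively open set $\mathcal D\subset\overline{B^*\partial M}$ *covers* $\hat M$ if every point of $\hat M$ lies on a maximal geodesic of finite length, without conjugate points, whose tangential momentum is in $\mathcal D$ whenever it enters $\hat M$ or is tangent to the boundary.

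**Corollary 4.** *If $g\in\mathcal R$, if $\mathcal D$ covers the competitor $\hat M$, and if $\hat\sigma=\sigma$ on $\mathcal D$, then the two manifolds are isometric by a map fixing the boundary.*

A set that is complete for a metric in the sense of [SU09] covers $M$ for all nearby metrics. So for $g\in\mathcal R$, Corollary 4 removes from the generic uniqueness theorem of [SU09] the closeness of the metrics, the topological condition and the travel times. It also asks for one geodesic per point instead of one per covector.

Our set $\mathcal R$ is not explicit, we do not show that it is open, and we obtain no stability estimate. The earlier results for specified metrics and their neighborhoods are therefore not subsumed.

### Method

By Baire's theorem, a competitor of a generic $g$ persists for a dense set of small perturbations of $g$. We control only a fixed number of derivatives of the perturbed competitors. The main estimate (§3) shows that this suffices to locate the strongest oscillations of their scattering maps, however small those are. Comparing with the effect of a small bump added to $g$, we find that geodesics which meet in $M$ also meet in $\hat M$ (§4). This gives rigidity near one geodesic. A continuation argument in the space of geodesics then passes through conjugate points (§§5–6).

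## 2. Notation and the local theorem

Put $m=n-1\ge2$ and embed $M$ in its double $N$. Until §7, $g$ is a metric on $N$. Fix a countable family of co-oriented hypersurfaces, called *screens*: $\partial M$ and the rational coordinate hyperplanes of a finite atlas, each with both co-orientations. Every geodesic crosses screens transversally at a dense set of times.

A finite family of compact geodesic segments is *free* if the map to the projectivized tangent bundle given by their tangent lines is injective on the disjoint union of the parameter intervals. This is an open condition. A free family has only finitely many crossings and self-crossings. A chord is free: it cannot repeat a velocity, and no geodesic takes two opposite velocities.

A *passage* is a free unit speed geodesic $\gamma:[0,l]\to N$ that leaves a screen $H_0$ on the positive side and ends on a screen $H_1$, transversally at both ends. Let $z_0\in T^*H_0$ be its initial tangential momentum. For $z$ near $z_0$, the geodesic $\gamma_z$ meets $H_1$ at a time $l(z)$ near $l$, with tangential momentum $S_g(z)$. The map $S_g$ is a local symplectomorphism, and it depends continuously on $g$ in $C^\infty$.

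Write $\pi(z,t)=\gamma_z(t)$. The map $(z,t)\mapsto\dot\gamma_z(t)$ is a local diffeomorphism into $SN$. For $a\in T_z(T^*H_0)$, let $J_a(t)$ be the component of $d_z\pi(a)$ normal to $\gamma_z$. This identifies $T_z(T^*H_0)$ with the normal Jacobi fields, and the symplectic form becomes
$$\omega(a,b)=\langle J_a',J_b\rangle-\langle J_a,J_b'\rangle .$$
The space $L_z(t)=\{a:J_a(t)=0\}$ is Lagrangian, and it is the projection of $\ker d\pi(z,t)$. A nonzero covector $\zeta=\omega(a,\cdot)$ annihilates $L_z(t)$ exactly when $J_a(t)=0$. We then call $t$ a *zero* of $\zeta$. This is the usual description of the canonical relation of the X-ray transform; compare [HU].

A *twin* of the passage is a unit speed geodesic $\hat\gamma:[0,\hat l]\to\hat N$ in any Riemannian $n$-manifold, with the following properties. It is transversal at its ends to hypersurfaces $\hat H_0,\hat H_1$, which are identified isometrically with neighborhoods of the ends of $\gamma$ in $H_0,H_1$. Its initial tangential momentum is $z_0$, and $\hat S=S_g$ near $z_0$.

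An *isometry along $\gamma$ onto $\hat\gamma$* is a family of germs of local isometries $\psi_t$ at $\gamma(t)$, with $\psi_t(\gamma(t))=\hat\gamma(t)$, such that a representative of $\psi_t$ also represents $\psi_{t'}$ for $t'$ near $t$. At the ends, the germs are defined only on the closed side of the screen that contains the segment.

**Theorem 5.** *There is a residual set $\mathcal R_1\subset\mathcal M(N)$ with the following property. If $g\in\mathcal R_1$ and a passage $\gamma$ has a twin $\hat\gamma$ without conjugate points, then $\hat l=l$ and there is an isometry along $\gamma$ onto $\hat\gamma$ that extends the identifications of the end hypersurfaces.*

## 3. A uniform estimate for scattering maps

Fix screens $H_0,H_1$, and let $\mathbb B$ be the closed unit ball of $\mathbb R^m$. A *tube* $T=(h,\iota_0,\iota_1)$ consists of a metric $h$ on $[0,1]_t\times\mathbb B_x$ and embeddings $\iota_j:\mathbb B\to H_j$. With the $C^\infty$ topology, the tubes form a second countable space.

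Put $p=dx/dt$ and $w=(x,p)$. The geodesics of $h$ that are graphs over $t$ are the orbits of
$$X=\partial_t+p\cdot\partial_x+F\cdot\partial_p,\qquad F^i=(p^i\Gamma^0_{\alpha\beta}-\Gamma^i_{\alpha\beta})p^\alpha p^\beta,\quad p^0=1 .$$
Let $\kappa_j(w)\in T^*H_j$ be the tangential momentum of the unit vector in direction $(1,p)$ at $(j,x)$, transferred by $\iota_j$. The scattering map of the tube is $S_T=\kappa_1\circ\Phi\circ\kappa_0^{-1}$, where $\Phi$ is the flow from $t=0$ to $t=1$. Pulling back a neighborhood of a twin gives a tube whose axis $x=0$ is the twin, with $S_T=\hat S$ near $z_0$.

The function $F$ is polynomial in $p$, and $\kappa_j$ is a fixed smooth function of $p$, $h(j,x)$ and the 1-jet of $\iota_j$. Hence, on a small $C^2$ neighborhood of a tube and for bounded $p$,
$$|\partial_p^\alpha\partial_x^\beta F|+|\partial_p^\alpha\partial_x^\beta\kappa_j|\le C_\alpha\qquad\text{for }|\beta|\le1\text{ and all }\alpha. \tag{1}$$

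**Proposition 6.** *Let $T$ be a tube whose axis is a geodesic without conjugate points, and put $z_j=\kappa_j(0)$. Let $\varphi_1$ be a smooth real function near $z_1$ such that $d(\varphi_1\circ S_T)(z_0)$ is nonzero and has no zero along the axis. Then there are neighborhoods $\mathcal U$ of $T$ and $V_j$ of $z_j$ with the following property. For $u_0\in C_c^\infty(V_0)$, $\chi_1\in C_c^\infty(V_1)$ and every integer $s>2m$, there is $C$ such that*
$$\Big|\int u_1\chi_1e^{-i\lambda\varphi_1}dz\Big|\le C\lambda^{-s-n-1}\big(1+\|u_1\|_{C^s}\big),\qquad u_1=u_0\circ S_{T'}^{-1}, \tag{2}$$
*for all $T'\in\mathcal U$ and $\lambda\ge1$.*

Here $dz$ is Liouville measure. The essential point is that $\mathcal U$ does not depend on $s$.

**Proof.** Put $K=4n$. Choose a small $\delta>0$, and then a small $C^{K+3}$ neighborhood $\mathcal U$ of $T$. For $T'\in\mathcal U$, the orbits that meet $\{|w|\le2\delta\}$ exist on $[0,1]$ and stay close to $w=0$, and the flow maps are uniformly bounded in $C^{K+1}$. Take $V_j$ so small that orbits through $\kappa_j^{-1}(V_j)$ at time $j$ stay in $\{|w|<\delta\}$. We shrink these choices in Steps 3 and 5, independently of $s$. All constants are uniform in $T'\in\mathcal U$.

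For the tube $T'$, solve $Xu=0$ with $u(0)=u_0\circ\kappa_0$. Then $u$ is smooth, is supported in $|w|<\delta$, and satisfies $u(1)=u_1\circ\kappa_1$. Let $\tilde u(t,\xi,\eta)$ be its unitary Fourier transform in $(x,p)$. Define
$$\|u\|_k=\|\langle D_p\rangle^ku\|_{L^2(\mathbb R^{2m})},\qquad E_k(t)=\|u(t)\|_k+\|\nabla_xu(t)\|_{k-1},$$
$$I_k=\|E_k\|_{L^2(0,1)},\qquad \mathcal B=1+E_s(0)+E_s(1).$$
By (1) and the bounds on the flow,
$$\mathcal B\le C(1+\|u_1\|_{C^s}),\qquad \sup_tE_1(t)\le C,\qquad E_k(0)\le C_k\ \text{ for every }k. \tag{3}$$

*Step 1: transfer of regularity from $p$ to $x$.* We show that
$$I_k^2\le C\int_0^1\|u\|_k^2\,dt+C\mathcal B^2,\qquad 1\le k\le s. \tag{4}$$
This is a commutator estimate of the kind used in kinetic theory [Bou] and in the Pestov identity.

Put $W(\eta)=\langle\eta\rangle^{2k}$, $Q=\sum_iD_{x_i}(\partial_iW)(D_p)$ and $G=F\cdot\partial_p$. Since $\partial_t\tilde u=\xi\cdot\partial_\eta\tilde u-\widetilde{Gu}$,
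$$\frac d{dt}(Qu,u)=-\int W''(\eta)(\xi,\xi)|\tilde u|^2\,d\xi\,d\eta-\big((QG+G^*Q)u,u\big).$$
The integral is at least $\|\nabla_xu\|_{k-1}^2$.

The operator $QG+G^*Q=[Q,G]-(\operatorname{div}_pF)Q$ is a sum of terms $c\,\partial_p^\alpha\partial_{x_i}$ with $|\alpha|\le2k-1$ and $c\,\partial_p^\alpha$ with $|\alpha|\le2k$. The coefficients contain at most one $x$ derivative of $F$. Integrating by parts in $p$ only and using (1), we bound its contribution by $C\|u\|_kE_k$. Also $|(Qu,u)|\le CE_k^2$. Integration in $t$ and absorption give (4).

*Step 2: testing against oscillatory solutions.* Let $t_0\in[0,1]$ and $t_1\in\{0,1\}$. Let $v=ae^{-i\varphi}$ be supported on the orbits above, with $\varphi$ real, $X\varphi=0$ and $Xa+(\operatorname{div}_pF)a=0$. Suppose that on its support, for $t$ between $t_0$ and $t_1$,
$$|\partial_p\varphi|\ge c\rho(t),\qquad|\partial_p^\alpha\partial_p\varphi|\le C_\alpha\rho(t),\qquad|\partial_p^\alpha a|\le C_\alpha\qquad(|\alpha|\le K), \tag{5}$$
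where $\rho(t)\ge\lambda\ge1$. Suppose also that at $t=t_0$ these bounds hold for all $\alpha$. We claim that for all integers $k,k'\ge1$,
$$\Big|\int u(t_0)v(t_0)\,dw\Big|\le C\lambda^{-k'}\big(1+E_{k'}(t_1)\big)+C\lambda^{-k-K+m/2}I_k. \tag{6}$$

Let $\vartheta$ be an even cutoff, equal to $1$ for $|\eta|\le1/2$ and supported in $|\eta|\le1$. Put $\mu=c\lambda/4$, $P=\vartheta(D_p/\mu)$ and $P'=\vartheta(D_p/2\mu)$. For $|\eta|\le2\mu$ we have $|\partial_p\varphi+\eta|\ge c\rho/2$. Integration by parts in $p$ therefore gives
$$\|P'v(t)\|_{L^2}\le C\lambda^{-K+m/2},\qquad\|Pv(t_0)\|_{L^2}\le C\lambda^{-k'}. \tag{7}$$

The operator $P$ commutes with derivatives and with functions of $(t,x)$. Since $F$ is polynomial in $p$, the function $[X,P]u$ is a finite sum of terms
$$\mu^{-1}(\partial_i\vartheta)(D_p/\mu)\,\partial_{x_i}u,\qquad \mu^{-|\alpha|}(\partial^\alpha\vartheta)(D_p/\mu)\,(p^\beta\partial_{p_i}u)\quad(\alpha\ne0),$$
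multiplied by bounded functions of $(t,x)$. Each term has $p$-frequencies in $\mu/2\le|\eta|\le\mu$. Thus $[X,P]u=P'[X,P]u$ and $\|[X,P]u\|_{L^2}\le C\lambda^{-k}E_k(t)$.

Because $v$ solves the transposed equation,
$$\frac d{dt}\int v\,(1-P)u\,dw=-\int (P'v)\,[X,P]u\,dw .$$
Integrate from $t_0$ to $t_1$, and use (7) together with $\|(1-P)u(t_1)\|_{L^2}\le C\lambda^{-k'}E_{k'}(t_1)$. This proves (6).

*Step 3: every plane wave can be sent to one of the two ends.* Fix $t_0$ and $(\xi,\eta)$ with $|\eta|\ge1$. Solve $X\varphi=0$ with $\varphi(t_0)=\xi\cdot x+\eta\cdot p$. Let $p(t';t,w)$ be the slope at time $t'$ of the orbit through $(t,w)$. Since $\dot x=p$,
$$\partial_p\varphi(t,w)=(t_0-t)B^{\mathsf T}\xi+D^{\mathsf T}\eta . \tag{8}$$
Here $D=\partial_pp(t_0;t,w)$, and $B$ is the average of $\partial_pp(t';t,w)$ over $t'$ between $t$ and $t_0$. So the upper bounds for $\varphi$ in (5) hold with $\rho(t)=|\eta|+|t-t_0||\xi|$.

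For the lower bound, first take $T'=T$ and $w=0$, and write $\eta(t)=\partial_p\varphi(t,0)$. The matrix $B$ is the identity for $t=t_0$. It is invertible for $t\ne t_0$ because there are no conjugate points. Hence $B^{-1}$ is bounded on $[0,1]^2$.

Let $t_-\le t_0\le t_+$. Apply (8) with base time $t_-$ and covector $d_w\varphi(t_-,0)=(\xi_-,\eta(t_-))$. At $t=t_+$ it gives
$$(t_+-t_-)|\xi_-|\le C(|\eta(t_-)|+|\eta(t_+)|).$$
At $t=t_0$ it then gives the same bound for $|\eta|$. Since $|\xi|\le C(|\xi_-|+|\eta(t_-)|)$, we obtain
$$\rho(t_-)+\rho(t_+)\le C_0\big(|\eta(t_-)|+|\eta(t_+)|\big).$$
Consequently $|\eta(t)|\ge\rho(t)/C_0$ holds on all of $[0,t_0]$ or on all of $[t_0,1]$.

If $\delta$ and $\mathcal U$ are small, then $B$ and $D$ are uniformly close to their values on the axis of $T$. By (8), the lower bound in (5) then holds on the same interval with $c=1/(2C_0)$.

*Step 4: bootstrap.* Use this phase, and let $a(t_0)$ be a fixed cutoff equal to $1$ on $|w|\le\delta$ and supported in $|w|\le2\delta$. Then (6), with $\lambda=|\eta|$ and $k'=s$, gives
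$$|\tilde u(t_0,\xi,\eta)|\le C|\eta|^{-s}\mathcal B+C|\eta|^{-k-K+m/2}I_k\qquad(|\eta|\ge1).$$

Suppose $k+1\le s-2m$. Square this inequality, multiply by $|\eta|^{2k+2}$, and integrate over $|\eta|\ge1$, $|\xi|\le|\eta|^2$. The integrals converge because $2(k+1)+3m<2s$ and $K>2m+1$. Where $|\xi|\ge|\eta|^2$, use $|\eta|^{k+1}\le|\xi||\eta|^{k-1}$ instead. The region $|\eta|\le1$ is controlled by the $L^2$ norm. Altogether,
$$\int_0^1\|u\|_{k+1}^2dt\le C(\mathcal B+I_k)^2 .$$
By (4), $I_{k+1}\le C(\mathcal B+I_k)$. Induction from (3) yields $I_{s-2m}\le C\mathcal B$.

*Step 5: conclusion.* Take $t_0=1$, $t_1=0$, and
$$\varphi(1)=\lambda\,\varphi_1\circ\kappa_1,\qquad a(1)=(\chi_1\circ\kappa_1)|\det d\kappa_1| .$$
The hypothesis on $\varphi_1$ says that $\partial_p\varphi(t,0)\ne0$ for all $t\in[0,1]$ when $T'=T$. After shrinking $\mathcal U$ and $V_1$, (5) holds with $\rho=\lambda$. By (1), it holds at $t=1$ for all $\alpha$.

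Apply (6) with $k=s-2m$ and $k'=s+n+1$. Since $K-5m/2\ge n+1$, the bound $I_{s-2m}\le C\mathcal B$ and (3) give (2). ∎

## 4. Proof of Theorem 5

### Step 1: the residual set

Choose screens $H_0,H_1$, an open interval $I$ with rational ends, a member $V$ of a fixed countable base of $T^*H_0$, and a member $\mathcal U$ of a fixed countable base of the space of tubes. Let $\mathcal A$ be the set of $g'\in\mathcal M(N)$ for which some $T'\in\mathcal U$ has the following property:

> For every $z\in V$, the unit speed $g'$-geodesic leaving $H_0$ positively with tangential momentum $z$ exists, and it meets $H_1$ at a time in $I$ with tangential momentum $S_{T'}(z)$.

There are countably many such sets $\mathcal A$, and the boundary of each closed set $\overline{\mathcal A}$ is nowhere dense. Let $\mathcal R_1$ be the complement of all these boundaries. Then
$$g\in\mathcal R_1\cap\mathcal A\quad\Longrightarrow\quad\overline{\mathcal A}\text{ is a neighborhood of }g. \tag{9}$$

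Now let $g,\gamma,\hat\gamma$ be as in the theorem.

### Step 2: an inclusion of Lagrangian planes

We prove that, for $z$ near $z_0$,
$$L_z(t)\subset\bigcup_{0\le\tau\le\hat l(z)}\hat L_z(\tau),\qquad0\le t\le l(z). \tag{10}$$
The hypotheses persist for nearby $z$, so it suffices to take $z=z_0$. The right side is closed, so it suffices to treat times $t_0\in(0,l)$ such that $\gamma$ visits $\gamma(t_0)$ only once.

Suppose (10) fails at such a time. Then some $\zeta\ne0$ annihilates $L_{z_0}(t_0)$ and has no zero along $\hat\gamma$. The $z$ for which $\gamma_z$ passes through $\gamma(t_0)$ at a time near $t_0$ form a submanifold with tangent space $L_{z_0}(t_0)$. Choose a real function $\varphi$ vanishing on this submanifold, with $d\varphi(z_0)=\zeta$.

Apply Proposition 6 to a tube $T$ of the twin and to $\varphi_1=\varphi\circ S_g^{-1}$. Shrink $\mathcal U$ to a basic neighborhood of $T$. Choose a basic neighborhood $V\subset V_0$ of $z_0$ and an interval $I\ni l$ so small that $S_T=S_g$ on $V$, and that for all $g'$ near $g$ the geodesics from $V$ meet $H_1$ exactly once at times in $I$. Then $g\in\mathcal A$.

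Fix $u_0\in C_c^\infty(V)$ and $\chi_1\in C_c^\infty(V_1)$. Inequality (2) holds with $u_1=u_0\circ S_{g'}^{-1}$ for all $g'\in\mathcal A$ near $g$. For fixed $s$ and $\lambda$, both sides are continuous in $g'$. By (9), **there is a neighborhood of $g$, independent of $s$, on which (2) holds for every $s>2m$.** This neighborhood contains all smooth metrics in a $C^{k_0}$ ball about $g$, for some $k_0$. We now contradict this.

Use $(z,t)$ as coordinates in $SN$ along $\dot\gamma$, and regard functions of $z$ as functions on this part of $SN$. Near $\dot\gamma(t_0)$ we also use coordinates $(y,\theta)$, where $y$ are coordinates on $N$ centered at $\gamma(t_0)$. Then $\varphi=0$ on $\{y=0\}$. At $\dot\gamma(t_0)$, the covector $\partial_y\varphi$ is therefore nonzero and annihilates $\dot\gamma(t_0)$.

Let $U$ be the gradient of $u_0$ along the fibers of $SN$. Its value at $\dot\gamma(t_0)$ can be prescribed arbitrarily in $\dot\gamma(t_0)^\perp$. Choose a real $u_0$ with $U\cdot\partial_y\varphi>0$ there. Then choose a cutoff $\chi\ge0$ with $\chi(z_0)>0$ and sufficiently small support, and put $\chi_1=\chi\circ S_g^{-1}$.

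Take a nonzero bump function $b\ge0$ supported in a small ball about $0$, and an integer $r>\max(k_0,2n+3)$. Set
$$b_\lambda(y)=\lambda^{-r}b(\lambda y),\qquad g_\lambda=e^{2b_\lambda}g .$$
Then $g_\lambda\to g$ in $C^{k_0}$. The geodesics of $g_\lambda$, parametrized by $g$-length, satisfy $\nabla_vv=\nabla b_\lambda-db_\lambda(v)v$. So they are the orbits of $\partial_t+Y_\lambda$, where $Y_\lambda$ is vertical and $Y_\lambda u_0=U\cdot\partial_yb_\lambda$.

The field $Y_\lambda$ is bounded in $C^{r-1}$, is $O(\lambda^{2-r})$ in $C^1$, and vanishes near the ends. Hence $u_1=u_0\circ S_{g_\lambda}^{-1}$ is bounded in $C^{r-1}$, and
$$u_1\circ S_g=u_0-\int Y_\lambda u_0\,dt+O(\lambda^{4-2r}).$$

The integral of $u_0\chi e^{-i\lambda\varphi}$ is $O(\lambda^{-\infty})$, since $d\varphi\neq0$. Write $dz\,dt=\varrho\,dy\,d\theta$ with $\varrho>0$, and integrate by parts in $y$. As $S_g$ preserves Liouville measure,
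$$\int u_1\chi_1e^{-i\lambda\varphi_1}dz=-i\lambda\int b_\lambda\,(U\cdot\partial_y\varphi)\,\chi\,e^{-i\lambda\varphi}\varrho\,dy\,d\theta+O(\lambda^{-r-n}).$$
If the support of $b$ is small enough, then $|\lambda\varphi|\le1$ on the support of the integrand, because $\varphi=O(|y|)$. The real part of the last integral is then at least $c\lambda^{-r-n}$. So the left side has modulus at least $c'\lambda^{1-r-n}$ for large $\lambda$.

On the other hand, (2) with $s=r-1$ bounds it by $C\lambda^{-r-n}$. This contradiction proves (10).

### Step 3: points correspond to points

Fix $z$ and $t$. For $a\in L_z(t)\setminus0$, the field $\hat J_a$ has a zero $\tau(a)$ by (10). This zero is unique because there are no conjugate points, so it depends continuously on $a$. Since $L_z(t)$ is Lagrangian, as $a'\to a$ in $L_z(t)$ we have
$$0=\omega(a,a')=\langle\hat J_a'(\tau(a)),\hat J_{a'}(\tau(a))\rangle=\big(\tau(a)-\tau(a')\big)\big(|\hat J_a'(\tau(a))|^2+o(1)\big).$$
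Thus $\tau$ is locally constant on $L_z(t)\setminus0$. That set is connected, since $m\ge2$. Therefore
$$L_z(t)=\hat L_z(\tau(z,t))$$
for a continuous function $\tau(z,t)$.

Let $a(z,t)\in L_z(t)$ be a smooth nonzero local section. Then $\tau$ is a simple zero of one component of $\hat J_a$, so $\tau$ is smooth. Differentiating $J_a(t)=0$ and $\hat J_a(\tau)=0$ in $t$ gives
$$|J_a'(t)|^2=-\omega(a,\partial_ta)=\partial_t\tau\,|\hat J_a'(\tau)|^2 ,$$
so $\partial_t\tau>0$.

At the two ends, the Lagrangians correspond to the fibers of $T^*H_0$ and $T^*H_1$ for both metrics. Hence $\tau(z,0)=0$ and $\tau(z,l(z))=\hat l(z)$. So $\Theta(z,t)=(z,\tau(z,t))$ is a diffeomorphism from $\{0\le t\le l(z)\}$ onto $\{0\le\tau\le\hat l(z)\}$.

Let $\Pi\subset S\hat N$ be the image under $\Theta$ of a small piece of a fiber of $\pi$. It has dimension $m$. Since $L_z(t)=\hat L_z(\tau)$, the differential $d\hat\pi$ maps $T_v\Pi$ into $\mathbb Rv$ for each $v\in\Pi$. If $d\hat\pi|_{T\Pi}$ were nonzero somewhere, it would have constant rank one nearby. That part of $\Pi$ would then consist of unit tangents to a curve, which is impossible for $m\ge2$. (This rank argument also appears in [Yi, Proposition 3.2].)

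So $\hat\pi\circ\Theta$ is locally constant on the fibers of $\pi$. Both maps are submersions. Hence $\hat\pi\circ\Theta=\psi_t\circ\pi$ near $(z_0,t)$, for compatible germs of diffeomorphisms $\psi_t$. They extend the identifications at the ends, and they map each $\gamma_z$ to $\hat\gamma_z$ up to parametrization.

### Step 4: the maps are isometries

Put $\bar g=\psi_t^*\hat g$. At a point of $H_0$, let $A$ be the linear isometry between the two tangent spaces that is the identity on $TH_0$ and preserves the side into which the geodesics go. It maps $\dot\gamma_z(0)$ to $\dot{\hat\gamma}_z(0)$. So $A^{-1}d\psi_0$ has an open cone of eigenvectors and is scalar. It is the identity on $TH_0$, and hence $\bar g=g$ at points of $H_0$.

We now use the classical first integral of projectively equivalent metrics (see [MT]). At each point, $(\bar\nabla-\nabla)(v,v)$ is parallel to $v$ for an open cone of $v$, and hence for all $v$. So
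$$(\bar\nabla-\nabla)(v,v')=\alpha(v)v'+\alpha(v')v$$
for a one-form $\alpha$. Taking traces gives $\alpha=df$, where $2(n+1)f=\log(\det\bar g/\det g)$.

Along a $g$-geodesic, $\frac d{dt}\bar g(v,v)=4\,df(v)\,\bar g(v,v)$, so $e^{-4f}\bar g(v,v)$ is constant. On each $\gamma_z$ it equals $1$ at $H_0$. Thus $\bar g=e^{4f}g$ on an open cone at each point, and hence as tensors. Taking determinants gives $2(n+1)f=4nf$. So $f=0$ and $\bar g=g$. In particular $\tau=t$ and $\hat l=l$. ∎

## 5. Two further generic properties

**Lemma 7.** *Put $q=4n+1$. For $g$ in a residual set $\mathcal R_2\subset\mathcal M(N)$, the following hold.*

(a) *There are no $x\in N$, independent $e_1,e_2\in T_xN$, nonzero $\xi\in T_x^*N$ annihilating $e_1$ and $e_2$, and times $t_1,\dots,t_q\ne0$, with both of these properties:*

* *the segments $\exp_x(t(e_1+je_2))$, with $t$ between $0$ and $t_j$, form a free family;*
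* *the Jacobi fields along them with $J_j(0)=0$ and $J_j'(0)=\xi^\sharp$ satisfy $J_j(t_j)=0$ for all $j$.*

(b) *Every isometry between open subsets of $(N,g)$ is the identity.*

Part (b) is due to Sunada [Su]. We prove both parts together.

**Proof.** Consider $d$ equations in $g$ and a finite dimensional parameter $\mathbf c$, defined on an open set, with $d>\dim\mathbf c$. Assume that they are smooth on finite dimensional affine families of metrics, with derivatives continuous in $g$. Assume also that the derivative in $g$ is onto at every solution. Then the metrics admitting a solution form a meagre set.

Indeed, near a solution choose a finite dimensional space $\mathcal V$ of tensors along which the derivative stays onto. In each slice $g+\mathcal V$, the nearby solutions form a manifold of dimension less than $\dim\mathcal V$, so they project to a null set. If $\mathbf c$ is restricted to a small compact neighborhood, the nearby metrics admitting a solution thus form a relatively closed set with empty interior. Countably many such neighborhoods suffice.

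We use perturbations supported near a point of a geodesic. In Fermi coordinates $(t,y)$ they are given near $y=0$ by
$$-A_{ik}(t)\,y^iy^k\,dt^2,\qquad A\text{ symmetric}. \tag{11}$$
They preserve the geodesic and its parallel frames. Along it, they add $A$ to the Jacobi operator and $2\operatorname{tr}A$ to the scalar curvature.

(a) There are $q(n-1)$ equations and at most $4n+q<q(n-1)$ parameters. By freeness, we can support (11) near one time $t_*$ of the $j$th segment, close to $t_j$, and away from the rest of the family. With arclength as parameter, the variation of $J_j(t_j)$ is
$$-\int_0^{t_j}\mathcal J(t_j,t)A(t)J_j(t)\,dt ,$$
where $\mathcal J(\cdot,t)$ is the normal Jacobi matrix with value $0$ and derivative $\mathrm{Id}$ at $t$. For $t_*\ne t_j$ close to $t_j$, the matrix $\mathcal J(t_j,t_*)$ is invertible and $J_j(t_*)\ne0$. A symmetric matrix can send $J_j(t_*)$ to any vector. Concentrating $A$ near $t_*$ shows that the variations span the normal space. The other equations are unchanged, so the derivative is onto.

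(b) An isometry other than the identity gives two disjoint embedded geodesic arcs $c,c':[0,1]\to N$ along which the scalar curvatures agree. Impose this equality at the times $j/(q+1)$, $1\le j\le q$. These are $q$ equations in $4n$ parameters, and (11) varies them independently. ∎

## 6. Continuation through conjugate points

For a closed subset $Z$ of a manifold, let $\mathcal N(Z)$ be the set of nonzero covectors $df(z)$, where $f$ is smooth and $f|_Z$ has a local maximum at $z\in Z$. If $Z$ is a nonempty proper subset of a connected manifold, then $\mathcal N(Z)\ne\emptyset$: touch $Z$ by a coordinate ball from outside.

The next lemma is a form of the involutivity of normal sets, which goes back to Bony [Bon]; see [Hö, §8.5].

**Lemma 8.** *Let $\nu\in\mathcal N(Z)$, and let the smooth real functions $q_1,\dots,q_d$ vanish on $\mathcal N(Z)$ near $\nu$. For all small $a\in\mathbb R^d$, the time one Hamiltonian flow of $q_a=\sum a_jq_j$ takes $\nu$ to a point of $\mathcal N(Z)$.*

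**Proof.** Write $\nu=df(z_0)$, with $f(z_0)=0$ and $f\le0$ on $Z\cap B$ for a small closed coordinate ball $B$ about $z_0$. For $k=1,2$, solve
$$\partial_sf_k+q_a(z,d_zf_k)=0,\qquad f_k(0,z)=f(z)-k|z-z_0|^2 .$$
For small $a$, the solutions exist on $[0,1]\times B$ and stay $C^2$ close to their initial values. Every maximum point of $f_k(s,\cdot)$ on $Z\cap B$ is then interior to $B$. It gives an element of $\mathcal N(Z)$ near $\nu$, so $\partial_sf_k=0$ there. The Lipschitz function $s\mapsto\max_{Z\cap B}f_k(s,\cdot)$ therefore has derivative zero wherever it is differentiable. So it vanishes identically.

Let $(z(s),\zeta(s))$ be the orbit of $\nu$. By the method of characteristics, $f_1$ and $f_2$ have the same value at $z(s)$, and both have differential $\zeta(s)$ there. Their difference $f_1-f_2$ is strictly convex in $z$, so it is positive elsewhere. At a maximum point of $f_2$ on $Z\cap B$ we have $0=f_2\le f_1\le0$. That point must be $z(s)$, and so $(z(s),\zeta(s))\in\mathcal N(Z)$. ∎

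Now let $g\in\mathcal R_1\cap\mathcal R_2$. Let $\hat M$ be a competitor of $(M,g|_M)$, extended smoothly beyond its boundary. Let $\mathcal D_0\subset\mathcal C_g$ be open and connected, with $\hat\sigma=\sigma$ on $\mathcal D_0$. Then $\hat\gamma_z$ is also a chord for $z\in\mathcal D_0$.

Call $z\in\mathcal D_0$ *good* if $\hat\ell(z)=\ell(z)$ and there is an isometry $(\psi_t)$ along $\gamma_z$ onto $\hat\gamma_z$ that is the identity on $\partial M$ near both ends. Such an isometry maps each nearby chord $\gamma_{z'}$ onto $\hat\gamma_{z'}$. So the good set is open, and
$$\hat\pi=\psi_t\circ\pi\quad\text{near }(z,t),\text{ wherever }\pi\in M. \tag{12}$$
Let $Z\subset\mathcal D_0$ be the relatively closed set of points that are not good.

**Lemma 9.** *Every $(z_0,\zeta)\in\mathcal N(Z)$ has at least two zeros in $[0,\ell(z_0)]$.*

**Proof.** Write $\gamma=\gamma_{z_0}$ and $l=\ell(z_0)$. Choose $f$ with $f(z_0)=0$ and $df(z_0)=\zeta$, such that all nearby $z$ with $f(z)>0$ are good. By continuity, $\hat\ell(z_0)=l$.

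Let $t\in[0,l]$ not be a zero of $\zeta$. Then $(\pi,f)$ is a submersion at $(z_0,t)$. Complete it to coordinates $(y,f,\theta)$ on a small box, with $y=\pi$. On the part of the box where $y\in M$ and $f>0$, (12) shows that $\hat\pi$ is locally an isometry applied to $y$. For fixed $y$ this part is connected. So $\hat\pi=\psi_t(y)$ there, where $\psi_t$ is a local isometry on a *full* neighborhood of $\gamma(t)$ in $M$. It is the identity on $\partial M$, and $\psi_t(\gamma(t))=\hat\gamma(t)$ by continuity.

The identity $\hat\pi=\psi_t\circ\pi$ on $\{f>0\}$ determines these germs. They therefore form an isometry along each subinterval without zeros. If $\zeta$ has no zero, then $z_0$ is good, a contradiction.

Suppose that $\zeta$ has exactly one zero $t_*$, and first that $0<t_*<l$. Choose $t_-<t_*<t_+$ so that $\gamma|_{[t_-,t_+]}$ is a passage between screens $H_0,H_1$ and $\hat\gamma|_{[t_-,t_+]}$ has no conjugate points. Put $\hat H_0=\psi_{t_-}(H_0)$ and $\hat H_1=\psi_{t_+}(H_1)$.

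For *every* $z$ near $z_0$, the isometry along $[0,t_-]$ maps the initial part of $\gamma_z$ to that of $\hat\gamma_z$. Since $\hat\sigma(z)=\sigma(z)$, the isometry along $[t_+,l]$ does the same for the final parts. Hence $\hat\gamma|_{[t_-,t_+]}$ is a twin of the passage, and Theorem 5 gives an isometry along $[t_-,t_+]$.

This isometry agrees with $\psi_{t_\pm}$ on the screens and maps their sides in the same way. By normal coordinates, it agrees with $\psi_{t_\pm}$ as one-sided germs. The three pieces glue, so $z_0$ is good, again a contradiction.

If $t_*=0$, use the same argument with $t_-=0$ and $H_0=\partial M$. If $t_*=l$, use $t_+=l$ and $H_1=\partial M$. ∎

**Proposition 10.** *If one point of $\mathcal D_0$ is good, then all are.*

**Proof.** Suppose not, and take $(z_0,\zeta_0)\in\mathcal N(Z)$. Continue the geodesics in $N$ and define
$$\Lambda=\{(z,t,\xi):0\ne\xi\in T^*_{\gamma_z(t)}N,\ \xi(\dot\gamma_z(t))=0\},\qquad\beta(z,t,\xi)=(z,\xi\circ d_z\pi)\in T^*\mathcal D_0 .$$
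The Jacobi field corresponding to $\beta(z,t,\xi)$ has $J(t)=0$ and $J'(t)=\xi^\sharp$. This zero is simple, so $t$ and $\xi$ can locally be recovered smoothly from $J$. Thus $\beta$ is an immersion, of codimension $(4n-4)-(3n-2)=n-2$.

The map $\beta$ pulls the canonical one-form back to $\xi\circ d\pi$. This is also the pullback of the canonical one-form under the submersion $\Lambda\to T^*N$, $(z,t,\xi)\mapsto(\pi(z,t),\xi)$. The kernel of the pulled back symplectic form is therefore the tangent space to the fibers of this submersion. Locally these fibers are the spheres
$$\{v\in S_xN:\xi(v)=0\}, \tag{13}$$
of dimension $n-2$. So each local image of $\beta$ is coisotropic, and the Hamilton fields of its defining functions span the tangent spaces to the fibers (13).

The covector $\zeta_0$ has finitely many zeros $t_1,\dots,t_k$ in $[0,\ell(z_0)]$. By Lemma 9, every nearby element of $\mathcal N(Z)$ has a zero near one of them. So in a small neighborhood $O$ of $(z_0,\zeta_0)$, the set $\mathcal N(Z)$ is covered by $k$ local images $\Sigma_1,\dots,\Sigma_k$ of $\beta$, each closed in $O$.

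When finitely many closed sets cover a nonempty space, one of them has interior. Thus there is $\nu=\beta(z,t,\xi)\in\mathcal N(Z)\cap O$ near which $\mathcal N(Z)$ lies in a single $\Sigma_j$. Apply Lemma 8 to defining functions of $\Sigma_j$. It follows that $\mathcal N(Z)$ contains a neighborhood of $\nu$ in the fiber (13).

Put $x=\gamma_z(t)$ and $e_1=\dot\gamma_z(t)$. By Lemma 9, for every direction in $\ker\xi$ near $e_1$, the Jacobi field with $J=0$ and $J'=\xi^\sharp$ at $x$ has another zero on the corresponding chord. Since $n\ge3$, we may choose a small $e_2\in\ker\xi$ independent of $e_1$, and use the directions $e_1+je_2$ for $1\le j\le 4n+1$.

The resulting segments form a free family. Indeed, $(z',t')\mapsto\mathbb R\dot\gamma_{z'}(t')$ is a local diffeomorphism that is injective on $\{z_0\}\times[0,\ell(z_0)]$. It is therefore injective on a neighborhood of that set, and this neighborhood contains all the segments when $O$ and $e_2$ are small. This contradicts Lemma 7(a). ∎

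## 7. Proofs of the main results

Choose a dense $G_\delta$ set $\mathcal R_N\subset\mathcal R_1\cap\mathcal R_2$, and let $\mathcal R$ consist of the restrictions of its elements to $M$.

The set $\mathcal R$ is residual. Restriction is a continuous surjection of Polish spaces, and it is open by Seeley's extension theorem. The image $\mathcal R$ is an analytic set, so it has the Baire property. If it were not residual, it would be meagre in some nonempty open set. Preimages of meagre sets under continuous open maps are meagre, so $\mathcal R_N$ would also be meagre in a nonempty open set. This is impossible.

**Proof of Theorem 3.** Extend $g$ to an element of $\mathcal R_N$. By Theorem 5, each component of $\mathcal D$ contains a good point. By Proposition 10, all points of $\mathcal D$ are good. In particular $\hat\ell=\ell$ on $\mathcal D$.

Suppose $\hat\gamma_z(t)=\hat\gamma_{z'}(t')=\hat x$. The inverses of the two corresponding germs at $\hat x$ differ, on the interior, by an isometry between open subsets of $N$. By Lemma 7(b) and continuity, they coincide. So $\Psi$ is well defined.

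The chords near $\hat\gamma_z$ fill a neighborhood of $\hat x$ in $\hat M$. By (12), $\Psi$ equals the inverse germ there. Thus $\hat\Omega$ is open, and $\Psi$ is a local isometry that maps interior points to interior points and fixes boundary points.

If $\hat\Omega=\hat M$, then $\Psi$ is a covering of $M$, by compactness and connectedness. A boundary point has exactly one preimage, so $\Psi$ is an isometry. ∎

**Proof of Theorem 1.** Here $\mathcal C_g=B^*\partial M$, and $\hat\ell(z)=\ell(z)\to0$ as $|z|\to1$. Sufficiently short geodesics in $\hat M$ have no conjugate points. So Theorem 3 applies with $\mathcal D=B^*\partial M$.

It remains to show that the open set $\hat\Omega$, which contains $\partial M$, is closed. Suppose $\hat\gamma_{z_j}(t_j)\to\hat x$, and pass to a subsequence with $z_j\to z$. If $|z|<1$, then $\hat x$ lies on $\hat\gamma_z$. If $|z|=1$, then $\hat\ell(z_j)\to0$, so $\hat x\in\partial M$. Since $\hat M$ is connected, $\hat\Omega=\hat M$. ∎

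**Proof of Corollary 2.** For simple manifolds, the boundary distance function determines the boundary metric and the lens data [Mi]. Apply Theorem 1. ∎

**Proof of Corollary 4.** Let $\mathcal D'\subset\mathcal D$ be the open set of $z$ for which $\hat\gamma_z$ is a chord without conjugate points. Since $\sigma=\hat\sigma$ there, $\mathcal D'\subset\mathcal C_g$. By Theorem 3, it suffices to show that these chords fill $\hat M$. We argue as in [SU09, §2].

Given $\hat x\in\hat M$, take a geodesic through it as in the definition of covering. By maximality, it has arbitrarily short prolongations, in an extension of $\hat M$, whose ends lie outside $\hat M$. If the prolongation is short, then it and all nearby geodesics have no conjugate points. By compactness and the openness of $\mathcal D$, they enter $\hat M$ only with momenta in $\mathcal D$.

On this family, $(v,t)\mapsto\exp_{\hat x}(tv)$, with $|v|=1$, is a local diffeomorphism for $t\ne0$. By Sard's theorem, almost every nearby geodesic through $\hat x$ is transversal to $\partial M$. Such a geodesic contains a chord through $\hat x$ with initial momentum in $\mathcal D'$. ∎
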